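\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Erd\H os discrepancy along polynomial values of primes]{The Erd\H os discrepancy problem along shifted primes and polynomial values of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every sequence of signs, or of unit vectors in a Hilbert space,
has unbounded discrepancy on the homogeneous progressions whose difference is
a shifted prime $p-1$. Any given bound is exceeded for a positive proportion
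of the primes. More generally, for every nonconstant integer polynomial $P$
and every finite alphabet of integers, we decide whether some sequence has
bounded discrepancy along the differences $P(p)$. This happens exactly when
some periodic sequence does.
\end{abstract}

\maketitle

\section{introduction}

Answering a question of Erd\H os, Tao~\cite{T1} proved that for every sequence
$f$ of signs, or of unit vectors in a Hilbert space, the quantities
$$
\Delta_f(\delta)=\sup_{N\geq 1}\Bigl\|\sum_{j=1}^N f(j\delta)\Bigr\|,
\qquad \delta\in\N,
$$
admit no common bound. The history of the problem is told in~\cite{G}.
Weighted versions are due to Frantzikinakis~\cite{F}, and versions in which
only some of the progressions are allowed were studied by Hochberg and
Phillips~\cite{HP} and by Bosek and Grytczuk~\cite{BG}. We solve the problem
when the difference must be a shifted prime, or the value of a given polynomial
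at a prime.

\begin{theorem}\label{main}
Let $P\in\Z[x]$ be nonconstant with positive leading coefficient, and let
$\mathcal D$ be the set of positive values of $P$ at the primes. Assume that
either
\begin{enumerate}
\item $f\colon\N\to\{-1,1\}$, and every power of $2$ divides some element of
$\mathcal D$; or
\item $f$ is a sequence of unit vectors in a Hilbert space, and every prime
power divides some element of $\mathcal D$.
\end{enumerate}
Then for every $C$, the primes $p$ with $\Delta_f(P(p))>C$ have positive lower
density in the primes.
\end{theorem}

The polynomial $P$ is fixed from now on. Its degree is $d$ and its leading
coefficient is $a$. We ignore the finitely many primes with $P(p)\leq 0$.

Both parts apply to the differences $p-1$, $p+1$, $p^2-1$ and $(p-1)^d$. The
first part also applies to $p+c$ for every odd $c$. Thus Theorem~\ref{main} is
a counterpart for discrepancy of S\'ark\"ozy's theorem~\cite{S} on shifted
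primes in difference sets.

\begin{remark}
Neither divisibility hypothesis can be weakened, as the periodic sequences of
Section~\ref{periodic} show. Nor can positive density be replaced by density
one: for $f(n)=e^{2\pi in/3}$ we have $\Delta_f(p-1)=1$ whenever
$p\equiv 2\pmod 3$. Our argument is qualitative and gives no rate of growth.
\end{remark}

The unboundedness of $\Delta_f(p-1)$ would follow from Tao's theorem and the
prime tuples conjecture, which provides for each $N$ an integer $m$ such that
$m+1,2m+1,\dots,Nm+1$ are all prime. We know of no earlier unconditional proof.
The argument of~\cite{T1} begins by averaging over a set of differences that is
almost invariant under multiplication, so as to reduce to multiplicative
functions. No such set is available in $\mathcal D$, and multiplicative
functions play no role below. In particular we do not use Tao's theorem.

Call a prime $\ell$ \emph{exceptional} if some power of $\ell$ divides no
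element of $\mathcal D$. Let $\mathcal M$ be the set of positive integers all
of whose prime factors are exceptional, so that $1\in\mathcal M$. For a subset
$A$ of a Hilbert space and $q\geq 1$, put
$$
m_q(A)=\inf\{\|a_1+\dots+a_q\| : a_1,\dots,a_q\in A\}.
$$
Theorem~\ref{main} is a consequence of the following statement about arbitrary
alphabets.

\begin{theorem}[Zero-Sum Criterion]\label{crit}
Let $A$ be a bounded subset of a Hilbert space and let $f\colon\N\to A$. Assume
that $\Delta_f(P(p))$ is bounded on a set of primes of upper density $1$ in the
primes. Then $\inf_{q\in\mathcal M}m_q(A)=0$.
\end{theorem}

Indeed, in case (1) of Theorem~\ref{main} every $q\in\mathcal M$ is odd, and so
$m_q(\{-1,1\})=1$. In case (2) we have $\mathcal M=\{1\}$, and $m_1(A)=1$ for
the unit sphere $A$. For alphabets in a lattice the criterion gives a complete
answer.

\begin{corollary}\label{alph}
For a finite set $A\subset\Z^s$ the following are equivalent.
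\begin{enumerate}
\item Some $f\colon\N\to A$ satisfies
$\sup_{\delta\in\mathcal D}\Delta_f(\delta)<\infty$.
\item Some periodic $f\colon\N\to A$ does so.
\item For some $q\in\mathcal M$, zero is a sum of $q$ elements of $A$,
repetitions being allowed.
\end{enumerate}
\end{corollary}

For the differences $p+3$, for example, the only exceptional prime is $3$.
Bounded discrepancy is then possible with the alphabet $\{1,-2\}$ and
impossible with $\{1,-1\}$.

The one deep input is the following theorem. It is proved in~\cite{GT1} subject
to two conjectures, which were established in~\cite{GT2} and~\cite{GTZ}.

\begin{theorem}[Green, Tao and Ziegler]\label{gtz}
Let $\lambda_1,\dots,\lambda_k\colon\Z^r\to\Z$ be affine forms whose linear
parts are nonzero and pairwise nonproportional. For convex
$\mathcal K\subset[-N,N]^r$, the number of $z\in\mathcal K\cap\Z^r$ at which
all the forms are prime is
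$$
\Bigl(\beta_\infty\prod_{\ell}\beta_\ell+o(N^r)\Bigr)(\log N)^{-k}.
$$
Here $\beta_\infty$ is the volume of the part of $\mathcal K$ where all the
forms are positive, and $\beta_\ell$ is $(1-1/\ell)^{-k}$ times the proportion
of $z\in(\Z/\ell\Z)^r$ at which no form vanishes.
\end{theorem}

The main step in the proof of Theorem~\ref{crit} is to remove the condition that
a progression of difference $\delta$ starts at a multiple of $\delta$. For prime
differences, Tao's entropy decrement argument~\cite{T2} removes such a
condition by means of the Chinese remainder theorem and Hoeffding's inequality.
Frantzikinakis and Host~\cite{FH} drew spectral consequences from it. That
argument needs differences whose reciprocals have a divergent sum, which fails
here when $d\geq 2$. We keep its last two tools, but apply them in an arithmetic
Kakeya set, where there are far more progressions than points. The idea of
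positioning such a set by the Chinese remainder theorem appears in work of
Ruzsa~\cite{R} and of Green and Ruzsa~\cite{GR}.

\section{proof of theorem \ref{crit}}

We may assume that the Hilbert space is real and that $A$ lies in its unit ball.
Extend $f$ in any way to a map $\Z\to A$. By hypothesis there are a constant $C$
and a set $\mathcal P$ of upper density $1$ in the primes, on which $P$ is
positive, such that
\begin{equation}\label{hyp}
\Bigl\|\sum_{j=1}^k f(x+jP(p))\Bigr\|\leq C
\quad\text{whenever } p\in\mathcal P,\ k\geq 1,\ x\geq 0,\ P(p)\mid x .
\end{equation}

\subsection{}
The letter $\ell$ always denotes a prime, and $\nu_\ell$ is the $\ell$-adic
valuation. Write $\T=\mathbb R/\Z$ and $e(\theta)=e^{2\pi i\theta}$. The ring
$\Zh=\prod_\ell\Z_\ell$ acts on $\Q/\Z$, and its units preserve the order
$\ord\theta$ of each element. Put
$$
E_\ell=\{\nu_\ell(P(z)) : z\in\Z_\ell^\times,\ P(z)\neq 0\},
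\qquad e_\ell=\min E_\ell .
$$
Then $e_\ell=0$ for $\ell>\max(a,d+1)$. If $\ell$ is not exceptional then
$E_\ell$ is infinite, because every prime other than $\ell$ is an $\ell$-adic
unit. For $Q\geq 1$ let
$$
V_Q=\{v\in\Zh^\times : Qv\in P(\Zh^\times)\},
\qquad \mathcal Q=\{Q : V_Q\neq\emptyset\}.
$$
Each $V_Q$ is a product of local sets, and $Q\in\mathcal Q$ if and only if
$\nu_\ell(Q)\in E_\ell$ for all $\ell$. In particular
$Q_0=\prod_\ell\ell^{e_\ell}$ belongs to $\mathcal Q$.

We use the kernels
$$
D_k(\theta)=\sum_{j=1}^k e(j\theta),\qquad
\Phi_K=\frac1K\sum_{k=1}^K|D_k|^2,\qquad
\Psi_K=\min(\Phi_K,K/2).
$$
We have $\int_\T\Phi_K=(K+1)/2$. As $K\to\infty$, the functions $\Psi_K$
converge pointwise to
$$
\Psi(\theta)=\frac1{2\sin^2\pi\theta},\qquad \Psi(0)=\infty .
$$

\subsection{}
Everything that we need about $f$ is contained in the next theorem, whose proof
occupies Section~\ref{sec3}. Informally, $\sigma_Q$ is a spectral measure of the
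sequence $n\mapsto f(Qn)$, and (a) bounds its sums along progressions with an
arbitrary starting point. Put $B=C^2+1$.

\begin{theorem}\label{trans}
There are positive integers $W_K$ $(K\geq 1)$ and positive measures $\sigma_Q$
$(Q\geq 1)$ on $\T$, of mass at most $1$, with the following properties.
\begin{enumerate}
\item[(a)] If $n,v\in\Z$, $P(n)=Qv$ and $\gcd(nv,QW_K)=1$, then
$\int\Psi_K(v\theta)\,d\sigma_Q(\theta)\leq B$.
\item[(b)] For all $Q,m,q\geq 1$ we have
$\sigma_{Qm}\{\theta : q\theta\neq 0\}\leq m\,\sigma_Q\{\theta : mq\theta\neq 0\}$.
\item[(c)] For all $Q,q\geq 1$ and $v\in\Z$ we have
$\int|D_q(v\theta)|^2\,d\sigma_Q(\theta)\geq m_q(A)^2$.
\end{enumerate}
\end{theorem}

\subsection{}
We first show that these measures live on the rationals, with some uniformity
in $Q$.

\begin{proposition}\label{tight}
For every $\varepsilon>0$ there is an integer $q_\varepsilon\geq 1$ such that
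$\sigma_Q\{\theta : q_\varepsilon Q^{2d}\theta\neq 0\}\leq\varepsilon$ for all
$Q\in\mathcal Q$.
\end{proposition}

\begin{proof}
By Fatou's lemma we can fix $K$ with $\int_\T\Psi_K>2B/\varepsilon$. There is a
$q_0$ such that
\begin{equation}\label{weyl}
\lim_{N\to\infty}\frac1N\sum_{m=1}^N\Psi_K(S(m))\geq B/\varepsilon
\end{equation}
for every real polynomial $S$ of degree at most $d$ in which the coefficient of
$m^d$ has order greater than $q_0$, possibly infinite, in $\T$. Indeed, if some
nonconstant coefficient is irrational, this follows from Weyl's theorem.
Otherwise let $q>q_0$ be the least common denominator of the nonconstant
coefficients. By Hua's estimate \cite[Theorem~7.1]{V}, the mean value of
$e(hS(m))$ is $O_d((|h|/q)^{1/(2d)})$ for each integer $h\neq 0$. It remains to
approximate $\Psi_K$ uniformly by a trigonometric polynomial.

Let $Q\in\mathcal Q$. Take $z\in\Zh^\times$ with $P(z)\in Q\Zh^\times$, and an
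integer $n_0\equiv z\pmod{Q^2W_K}$. Property (a) applies to $n=n_0+Q^2W_Km$ for
every $m$. The corresponding $v$ is a polynomial in $m$ with leading coefficient
$aQ^{2d-1}W_K^d$. Averaging (a) over $m$ and using \eqref{weyl}, we find that
the set of $\theta$ for which $aQ^{2d-1}W_K^d\theta$ has order greater than
$q_0$ has measure at most $\varepsilon$. We take $q_\varepsilon=q_0!\,aW_K^d$.
\end{proof}

In particular $\sigma_Q$ is carried by $\Q/\Z$ when $Q\in\mathcal Q$. It follows
that for all $v\in V_Q$ and $q\geq 1$,
\begin{equation}\label{energy}
\int\Psi(v\theta)\,d\sigma_Q(\theta)\leq B,\qquad
\int|D_q(v\theta)|^2\,d\sigma_Q(\theta)\geq m_q(A)^2 .
\end{equation}
To see this, write $Qv=P(z)$ with $z\in\Zh^\times$, and take integers $n_j\to z$
in $\Zh$. For fixed $K$ and large $j$, the number $v_j=P(n_j)/Q$ is an integer
and $\gcd(n_jv_j,QW_K)=1$. For each $\theta\in\Q/\Z$ we have $v_j\theta=v\theta$
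once $j$ is large. By dominated convergence the inequalities in (a) and (c) hold
for $v$. We then let $K\to\infty$ and use Fatou's lemma.

\subsection{}
Next we show that a prime disappears from the denominators when we pass to the
multiples of a high power of it. Put
$$
\rho_\ell(Q)=\sigma_Q\{\theta\in\Q/\Z : \ell\mid\ord\theta\}.
$$

\begin{proposition}\label{sob}
For every prime $\ell$ there is a constant $B_\ell$ such that
$\sum_{k\geq 0}\rho_\ell(Q\ell^k)\leq B_\ell$ for all $Q\in\mathcal Q$ with
$\nu_\ell(Q)=e_\ell$.
\end{proposition}

\begin{proof}
The set of $z\in\Z_\ell^\times$ with $\nu_\ell(P(z))=e_\ell$ is open and
nonempty, so it contains a point $z_0$ with $P'(z_0)\neq 0$. By Hensel's lemma,
$P(\Z_\ell^\times)$ contains $P(z_0)(1+\ell^c\Z_\ell)$ for some $c\geq 1$
depending only on $P$ and $\ell$. Hence $V_Q$ contains a coset of
$1+\ell^c\Z_\ell$, regarded as a subgroup of $\Zh^\times$.

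Let $v$ be uniformly distributed on this coset. Let $\theta\in\Q/\Z$ and
$j(\theta)=\nu_\ell(\ord\theta)$. Then $v\theta$ is uniformly distributed on a
coset of the subgroup of $\T$ of order $n=\ell^{\max(j(\theta)-c,0)}$. One of
its $n$ points is within $1/(2n)$ of $0$, and there $\Psi\geq 2n^2/\pi^2$. So
the mean of $\Psi(v\theta)$ is at least $n/5$, and \eqref{energy} gives
\begin{equation}\label{moment}
\int\ell^{j(\theta)}\,d\sigma_Q(\theta)\leq 5B\ell^c .
\end{equation}

If $\ell\nmid q$, property (b) gives
$\rho_\ell(Q\ell^k)\leq\ell^k\sigma_Q\{\theta : \ell^kq\theta\neq 0\}$. Let $q$
be the largest divisor of $N!$ prime to $\ell$, and let $N\to\infty$. We obtain
$$
\rho_\ell(Q\ell^k)\leq\ell^k\sigma_Q\{\theta : j(\theta)>k\}.
$$
Since $\sum_{0\leq k<j}\ell^k\leq\ell^j$, the proposition follows from
\eqref{moment}.
\end{proof}

\subsection{}
We can now remove all the nonexceptional primes at once.

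\begin{proof}[\textbf{Proof of Theorem \ref{crit}, assuming Theorem \ref{trans}}]
Let $S_N$ be the set of nonexceptional primes up to $N$. Choose
$Q\in\mathcal Q$ at random as follows. For $\ell\notin S_N$ let
$\nu_\ell(Q)=e_\ell$. For $\ell\in S_N$ let the exponents $\nu_\ell(Q)$ be
independent, each uniform among the $M$ smallest elements of the infinite set
$E_\ell$. Conditioning on the other exponents and using Proposition~\ref{sob},
we see that $\rho_\ell(Q)$ has mean at most $B_\ell/M$ for $\ell\in S_N$. Taking
$M$ large, we find $Q_N\in\mathcal Q$ such that all prime factors of $Q_N/Q_0$
lie in $S_N$ and
\begin{equation}\label{small}
\sum_{\ell\in S_N}\rho_\ell(Q_N)\leq 1/N .
\end{equation}
Pick $v_N\in V_{Q_N}$, and let $\tau_N$ be the image of $\sigma_{Q_N}$ under
$\theta\mapsto v_N\theta$. Let $\tau$ be a weak limit point of the measures
$\tau_N$. Since $\Psi$ is lower semicontinuous, \eqref{energy} gives
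\begin{equation}\label{limit}
\int\Psi\,d\tau\leq B,\qquad
\int|D_q|^2\,d\tau\geq m_q(A)^2\quad(q\geq 1).
\end{equation}
In particular $\tau\{0\}=0$.

We claim that $\tau$ is carried by the points whose order lies in $\mathcal M$.
Given $\varepsilon>0$, let $q'$ be the largest divisor of
$q_\varepsilon Q_0^{2d}$ in $\mathcal M$. If $q_\varepsilon Q_N^{2d}\theta=0$ and
$q'\theta\neq 0$, then $\ord\theta$ is divisible by a nonexceptional prime
factor of $q_\varepsilon Q_N$. For large $N$ all such primes belong to $S_N$.
Multiplication by $v_N$ preserves orders, so Proposition~\ref{tight} and
\eqref{small} give
$$
\tau_N\{\theta : q'\theta\neq 0\}\leq\varepsilon+1/N .
$$
This set is open, so its $\tau$-measure is at most $\varepsilon$. The claim
follows.

For $\theta\neq 0$ we have
$|D_q(\theta)|^2\leq 2\Psi(\theta)\one_{q\theta\neq 0}$. Let $q$ be the largest
divisor of $N!$ in $\mathcal M$, and let $N\to\infty$. By the claim, the first
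inequality in \eqref{limit} and dominated convergence,
$\int|D_q|^2\,d\tau\to 0$. The second inequality in \eqref{limit} now gives
$m_q(A)\to 0$.
\end{proof}

\subsection{}\label{periodic}
Here are the periodic examples. Let $q\in\mathcal M$, and let
$a_0,\dots,a_{q-1}$ be vectors with sum zero. Choose $b$ such that
$\nu_\ell(\delta)\leq b$ for all $\delta\in\mathcal D$ and all $\ell\mid q$. Put
$f(n)=a_j$, where $j\equiv\lfloor n/q^b\rfloor\pmod q$. Then $f$ is a function
on $\Z/q^{b+1}\Z$, and it sums to zero on every coset of the subgroup generated
by $q^b$. For $\delta\in\mathcal D$, the subgroup generated by $\delta$ is a
union of such cosets. Hence $\Delta_f(\delta)\leq q^{b+1}\max_j\|a_j\|$.

This proves that (3) implies (2) in Corollary~\ref{alph}. Clearly (2) implies
(1), and (1) implies (3) by Theorem~\ref{crit}. Taking for $q$ an exceptional
prime and for the $a_j$ the $q$-th roots of unity, we also see that both
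divisibility hypotheses of Theorem~\ref{main} are necessary.

\section{proof of theorem \ref{trans}}\label{sec3}

We write $\E_{y\in T}$ for the average over a finite set $T$. Three auxiliary
facts come first.

\subsection{}
The first provides Kakeya sets for polynomial patterns. For linear patterns such
sets are classical, see~\cite{GR}. The degree is lowered by taking differences,
as in Bergelson's PET induction~\cite{B}.

\begin{proposition}\label{kakeya}
Let $G$ be an abelian group, let $\varphi_1,\dots,\varphi_s$ be polynomials in
one integer variable with coefficients in $G$, and let $\eta>0$. There are a
finite nonempty set $T\subset\N$ and elements $\xi_y\in G$ $(y\in T)$ such that
$$
|\{\xi_y+\varphi_i(y) : y\in T,\ 1\leq i\leq s\}|\leq\eta|T| .
$$
\end{proposition}

\begin{proof}
We use induction on an upper bound $h$ for the degrees, and for fixed $h$ on
$s$, treating all $G$ and $\eta$ together. If $h=0$, take $\xi_y=0$ and $T$
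large. If $s=1$, take $\xi_y=-\varphi_1(y)$ and $T$ large.

Let $h\geq 1$ and $s\geq 2$. Let $G'$ be the group of polynomials in $z$ of
degree less than $h$ with coefficients in $G$. Then
$\psi_i(y)=\varphi_i(z+y)-\varphi_i(z)$ is a polynomial in $y$ of degree at most
$h$ with coefficients in $G'$. By the induction on $s$, there are $T_1$ and
$\alpha_y\in G'$ with
$$
|\{\alpha_y+\psi_i(y) : y\in T_1,\ i<s\}|\leq\frac{\eta}{2s}|T_1| .
$$
Put $M=\max T_1$ and $\beta_y=\alpha_y+\psi_s(y)\in G'$. The polynomials
$z\mapsto\beta_y(Mz)$, for $y\in T_1$, have degree less than $h$. So there are
$T_2$ and $\zeta_z\in G$ with
$$
|\{\zeta_z+\beta_y(Mz) : z\in T_2,\ y\in T_1\}|\leq\frac{\eta}{2}|T_2| .
$$
Let $T=\{Mz+y : z\in T_2,\ y\in T_1\}$, which has $|T_1||T_2|$ elements, and put
$$
\xi_{Mz+y}=\zeta_z-\varphi_s(Mz)+\alpha_y(Mz).
$$
Then
$$
\xi_{Mz+y}+\varphi_i(Mz+y)
=\zeta_z+\varphi_i(Mz)-\varphi_s(Mz)+\bigl(\alpha_y+\psi_i(y)\bigr)(Mz).
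$$
For $i=s$ this takes at most $\eta|T_2|/2$ values. For each $i<s$ and each $z$
it takes at most $\eta|T_1|/(2s)$ values. The total is at most $\eta|T|$.
\end{proof}

\subsection{}
The second supplies elements of $\mathcal P$ at which the values of $P$ are
essentially coprime.

\begin{proposition}\label{primes}
Let $r\geq 2$, and let $\lambda_1,\dots,\lambda_k$ be as in Theorem~\ref{gtz},
with linear parts having nonnegative coefficients. Let
$M,Q_1,\dots,Q_k\in\N$. Assume that some $\hat z\in\Zh^r$ satisfies
$\lambda_j(\hat z)\in\Zh^\times$ and $P(\lambda_j(\hat z))\in Q_j\Zh^\times$ for
all $j$. Then there is $z\in\Z^r$ with $z\equiv\hat z\pmod M$ such that every
$\lambda_j(z)$ lies in $\mathcal P$, and the numbers $P(\lambda_j(z))/Q_j$ are
integers, coprime to each other and to $M$.
\end{proposition}

\begin{proof}
Let $w$ be a large integer. We require that $w>aMQ_1\cdots Q_k$, and that the
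linear parts be nonzero and pairwise independent modulo every prime $\ell>w$.
Put $W=w!\,MQ_1\cdots Q_k$. Let $Z_N$ be the set of integer points
$z\in[1,N]^r$ with $z\equiv\hat z\pmod W$ at which all the forms are prime. For
$z\in Z_N$, each $P(\lambda_j(z))/Q_j$ is an integer with no prime factor up to
$w$. Put
$$
Y_N=\Bigl(\frac NW\Bigr)^r\Bigl(\frac{W}{\phi(W)\log N}\Bigr)^k ,
$$
where $\phi$ is Euler's function. We apply Theorem~\ref{gtz} in the residue
class of $\hat z$. The local factors are $(1-1/\ell)^{-k}$ for $\ell\leq w$, and
$1+O_k(\ell^{-2})$ for $\ell>w$. Hence $|Z_N|\geq Y_N/2$ if $w$ is large and $N$
is large in terms of $w$. We discard three kinds of points of $Z_N$.

First, suppose that two of the numbers $P(\lambda_j(z))$ share a prime factor
$\ell$ with $w<\ell\leq(\log N)^{k+2}$. For given $\ell$, this confines $z$ to
at most $k^2d^2\ell^{r-2}$ classes modulo $W\ell$. In such a class, each prime
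$\ell'\nmid W\ell$ divides one of the forms with density
$k/\ell'+O_k(\ell'^{-2})$. Sieving by these primes up to a small power of $N$,
the standard upper bound sieve \cite[Chapter~6]{IK} shows that the class
contains
$$
O_{k,r}\Bigl(\Bigl(\frac N{W\ell}\Bigr)^r\Bigl(\frac{\log w}{\log N}\Bigr)^k\Bigr)
=O_{k,r}(\ell^{-r}Y_N)
$$
points of $Z_N$, for large $N$. Summing over $\ell$, we discard
$O_{k,r,d}(Y_N/w)$ points. Fix $w$ so that this is at most $Y_N/4$.

Second, suppose that $P(\lambda_i(z))$ and $P(\lambda_j(z))$, with $i\neq j$,
share a prime factor $\ell>(\log N)^{k+2}$. There are $O(N)$ choices for
$\lambda_i(z)$, then $O(\log N)$ for $\ell$, then $O(N/\ell+1)$ for
$\lambda_j(z)$, and then $O(N^{r-2})$ for $z$. So we discard
$O(N^r(\log N)^{-k-1})=o(Y_N)$ points.

Third, suppose that $\lambda_j(z)\notin\mathcal P$ for some $j$. The forms are at
most $cN$ on $[1,N]^r$, for a constant $c$. Let $N\to\infty$ along a sequence
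for which only $o(N/\log N)$ primes up to $cN$ lie outside $\mathcal P$. The
pairs $(z,z')$ with $\lambda_j(z)=\lambda_j(z')$ form a lattice of rank $2r-1$.
On it, the $2k-1$ forms $\lambda_j(z)$, $\lambda_i(z)$, $\lambda_i(z')$, where
$i\neq j$, have nonzero and pairwise nonproportional linear parts. By
Theorem~\ref{gtz}, the number of such pairs in $Z_N^2$ is
$O(N^{2r-1}(\log N)^{1-2k})$. By the Cauchy--Schwarz inequality we discard
$o(N^r(\log N)^{-k})=o(Y_N)$ points.

For a suitable large $N$ some point remains, and it has the required properties.
\end{proof}

\subsection{}
The third is a variant of the van der Corput property of polynomials without
constant term, due to Kamae and Mend\`es France~\cite{KM}.

\begin{proposition}\label{vdc}
Let $\Phi\colon\T\to\mathbb R$ be continuous. There is a finite nonempty set
$I\subset\N$ such that every real polynomial $S$ of degree at most $d$ satisfies
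$$
\E_{i\in I}\Phi(S(i))\geq\min\Bigl(\Phi(S(0)),\int_\T\Phi\Bigr)-1 .
$$
\end{proposition}

\begin{proof}
The semigroup $(\N,\times)$ acts on $\T^{d+1}$ by
$n\cdot\alpha=(\alpha_0,n\alpha_1,\dots,n^d\alpha_d)$. Put
$F(\alpha)=\Phi(\alpha_0+\dots+\alpha_d)$ and
$F_0(\alpha)=\min(\Phi(\alpha_0),\int\Phi)$. If $S$ has coefficients $\alpha$,
then $\Phi(S(n))=F(n\cdot\alpha)$.

Suppose that the assertion fails for each set $I_N$ of a F\o lner sequence in
$(\N,\times)$, with coefficients $\alpha^{(N)}$. A weak limit point $\mu$ of the
measures $\E_{i\in I_N}\delta_{i\cdot\alpha^{(N)}}$ is invariant under the
action, and $\int(F-F_0)\,d\mu\leq-1$. By invariance and bounded convergence,
$$
\int F\,d\mu=\int\lim_{m\to\infty}\lim_{N\to\infty}
\frac1N\sum_{n=1}^N F\bigl((m!\,n)\cdot\alpha\bigr)\,d\mu(\alpha).
$$
The integrand equals $\Phi(\alpha_0)$ if $\alpha_1,\dots,\alpha_d$ are rational.
Otherwise it equals $\int\Phi$, by Weyl's theorem. In both cases it is at least
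$F_0(\alpha)$, a contradiction.
\end{proof}

\subsection{}
We now construct the measures.

\begin{proof}[\textbf{Proof of Theorem \ref{trans}}]
There are five steps.

(i) \emph{The differences.} Let $I_K$ be the set given by Proposition~\ref{vdc}
for $\Phi_K$, and let $W_K$ be the factorial of
$\max(a,\max I_K,(d+1)|I_K|)$. Enumerate as $(K_s,Q_s,n_s)$, $s\geq 1$, all the
triples $(K,Q,n)$ that occur in (a). In the ring $\Lambda=\Z[Y_1,Y_2,\dots]$ put
$$
R_{s,i}=P(n_s+iQ_sY_s)\in Q_s\Lambda,\qquad i\in I_{K_s}.
$$
For each $s$ there is $\hat t_s\in\Zh$ such that
\begin{equation}\label{adm}
n_s+iQ_s\hat t_s\in\Zh^\times,\qquad
P(n_s+iQ_s\hat t_s)\in Q_s\Zh^\times\qquad(i\in I_{K_s}).
\end{equation}
Indeed, at a prime dividing $Q_sW_{K_s}$ we take the component $0$. Modulo any
other prime $\ell$, the polynomial $\prod_i(n_s+iQ_st)P(n_s+iQ_st)$ in $t$ has
degree exactly $(d+1)|I_{K_s}|<\ell$, so it is nonzero at some point.

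Fix $r\geq 1$. Let $U_r$ be the set of polynomials in $Y_1,\dots,Y_r$ of degree
at most $r$ with coefficients in $\{0,\dots,r\}$. Let $\Omega$ be the finite set
of all $\omega=(s,i,k,u)$ with $1\leq s,k\leq r$, $i\in I_{K_s}$ and $u\in U_r$.
In the next two steps we find a finite nonempty set $T$, integers $x_y$ and ring
homomorphisms $\pi_y\colon\Lambda\to\Z$ $(y\in T)$ such that, for \emph{every}
$(s,i,k,u)\in\Omega$,
\begin{equation}\label{key}
\E_{y\in T}\,\one_{Q_s\mid x_y+\pi_y(u)}
\Bigl(\Bigl\|\sum_{j=1}^k f\bigl(x_y+\pi_y(u+jR_{s,i})\bigr)\Bigr\|^2-C^2\Bigr)
\leq\frac1r .
\end{equation}

(ii) \emph{A random selection.} Put $\varepsilon=1/(r(C^2+2))$, and let $\eta>0$
be small in terms of $r$, $\varepsilon$ and $|\Omega|$. Let
$G=\Z[t_1,\dots,t_r,L]$. For $w\in\Lambda$ and $y\in\Z$, let $w^y\in G$ be
obtained by substituting $t_s+Ly$ for $Y_s$ when $s\leq r$, and $0$ when $s>r$.
This is a polynomial in $y$ with coefficients in $G$. By
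Proposition~\ref{kakeya} there are $T\subset\N$ and $\xi_y\in G$ such that the
set
$$
X=\{\xi_y+(u+jR_{s,i})^y : y\in T,\ (s,i,j,u)\in\Omega\}
$$
has at most $\eta|T|$ elements. In particular $|T|\geq 1/\eta$.

Let $\hat z=(\hat t_1,\dots,\hat t_r,0)$. For $y\in T$ and $\omega=(s,i,k,u)$,
put $\kappa_{y,\omega}=1$ if $(\xi_y+u^y)(\hat z)\in Q_s\Zh$, and
$\kappa_{y,\omega}=0$ otherwise. For functions $g,g'$ from $X$ to a real Hilbert
space, put
$$
F_{y,\omega}(g,g')=\kappa_{y,\omega}\sum_{j,j'=1}^k
\bigl\langle g(\xi_y+(u+jR_{s,i})^y),\ g'(\xi_y+(u+j'R_{s,i})^y)\bigr\rangle .
$$
Choose $\omega(y)\in\Omega$, for $y\in T$, independently and uniformly at
random, and let
$$
F_\omega=\E_{y\in T}\bigl(|\Omega|\one_{\omega(y)=\omega}-1\bigr)F_{y,\omega}.
$$
For fixed $g,g'\colon X\to\{-1,1\}$, the number $F_\omega(g,g')$ is an average
of $|T|$ independent variables of mean zero, bounded by $|\Omega|r^2$. By
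Hoeffding's inequality, the probability that $|F_\omega(g,g')|>\varepsilon$ for
some $\omega$ and some such $g,g'$ is at most
$$
2|\Omega|\,4^{\eta|T|}\exp\Bigl(-\frac{\varepsilon^2|T|}{2|\Omega|^2r^4}\Bigr).
$$
This is less than $1$ if $\eta$ is small enough. Fix a choice of the $\omega(y)$
for which this event does not occur.

Grothendieck's inequality, whose real constant is less than $2$
(see~\cite{K}), gives $|F_\omega(g,g)|\leq 2\varepsilon$ for every $g$ with
values in the unit ball of a real Hilbert space. Moreover
$F_{y,\omega}(1,1)=k^2\kappa_{y,\omega}$ and $|F_\omega(1,1)|\leq\varepsilon$.
Hence, for all such $g$ and all $\omega$,
\begin{equation}\label{sample}
\E_{y\in T}\bigl(F_{y,\omega}(g,g)-C^2\kappa_{y,\omega}\bigr)
\leq|\Omega|\,\E_{y\in T}\one_{\omega(y)=\omega}
\bigl(F_{y,\omega}(g,g)-C^2\kappa_{y,\omega}\bigr)+\frac1r .
\end{equation}

(iii) \emph{Placing the configuration in the integers.} For $y\in T$ write
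$\omega(y)=(s,i,k,u)$, and consider the affine form
$$
\lambda_y(t_1,\dots,t_r,L)=n_s+iQ_s(t_s+Ly).
$$
Distinct values of $y$ give nonproportional linear parts. By \eqref{adm} we may
apply Proposition~\ref{primes} at $\hat z$, with $M=Q_1\cdots Q_r$. We obtain an
integer point $z\equiv\hat z\pmod M$ such that each $\lambda_y(z)$ lies in
$\mathcal P$. With $\delta_y=P(\lambda_y(z))$, the integers $\delta_y/Q_s$ are
coprime to each other and to $M$.

By the Chinese remainder theorem there is a multiple $x$ of $M$ such that, for
every $y\in T$ and with $(s,i,k,u)=\omega(y)$, the integer $x+(\xi_y+u^y)(z)$ is
a nonnegative multiple of $\delta_y/Q_s$. Define
$$
x_y=x+\xi_y(z),\qquad \pi_y(w)=w^y(z),\qquad
g(\zeta)=f(x+\zeta(z))\quad(\zeta\in X).
$$
For every $\omega=(s,i,k,u)$, we have $\kappa_{y,\omega}=1$ exactly when $Q_s$
divides $x_y+\pi_y(u)$. So the left sides of \eqref{key} and \eqref{sample}
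agree.

If $\omega=\omega(y)$ and $\kappa_{y,\omega}=1$, then $x_y+\pi_y(u)$ is a
nonnegative multiple of $\delta_y=\pi_y(R_{s,i})$. In this case \eqref{hyp}
gives $F_{y,\omega}(g,g)\leq C^2$. Hence the average on the right of
\eqref{sample} is at most $0$, and \eqref{key} follows.

(iv) \emph{Passing to the limit.} Carry out this construction for every $r$,
and take limits along a fixed nonprincipal ultrafilter. Write $b=x_y+\pi_y(u)$.
For a bounded quantity $\Theta$ depending on $(r,y,u)$, and for $Q\geq 1$, put
$$
\mathbb M_Q(\Theta)=\lim_r\ Q\,\E_{y\in T}\E_{u\in U_r}\one_{Q\mid b}\,\Theta .
$$
The sets $U_r$ form a F\o lner sequence in the additive group $\Lambda$.
Replacing $u$ by $u+1$ replaces $b$ by $b+1$, so $\mathbb M_Q(1)=1$. Replacing
$u$ by $u+Qw'$ preserves the condition $Q\mid b$, so
$$
\mathbb M_Q\bigl(\langle f(b+Q\pi_y(w)),f(b+Q\pi_y(w'))\rangle\bigr)
$$
depends only on $w-w'$. It is a positive definite function of $w-w'\in\Lambda$.
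By Bochner's theorem there is a measure $\mu_Q$ of mass at most $1$ on the
compact group $\mathrm{Hom}(\Lambda,\T)$ such that
\begin{equation}\label{spec}
\mathbb M_Q\Bigl(\Bigl\|\sum_j c_jf(b+Q\pi_y(w_j))\Bigr\|^2\Bigr)
=\int\Bigl|\sum_j c_je(\chi(w_j))\Bigr|^2d\mu_Q(\chi)
\end{equation}
for all finite families of $c_j\in\mathbb R$ and $w_j\in\Lambda$. Let $\sigma_Q$
be the image of $\mu_Q$ under $\chi\mapsto\chi(1)$.

(v) \emph{The three properties.} Let $(K,Q,n)=(K_s,Q_s,n_s)$ and $v=P(n)/Q$.
Average \eqref{key} over $u$, pass to the limit, and use \eqref{spec} with
$w_j=jR_{s,i}/Q$. This gives
$$
\int|D_k(\chi(R_{s,i}/Q))|^2\,d\mu_Q(\chi)\leq C^2
\qquad(k\geq 1,\ i\in I_K).
$$
We have $R_{s,i}/Q=v+\sum_{h=1}^d b_hi^hY_s^h$, with integers $b_h$ independent
of $i$. So $\chi(R_{s,i}/Q)$ is a polynomial in $i$ of degree at most $d$, with
constant term $v\chi(1)$. Average over $k\leq K$ and $i\in I_K$, and apply
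Proposition~\ref{vdc}. We obtain
$$
\int\bigl(\Psi_K(v\chi(1))-1\bigr)\,d\mu_Q(\chi)\leq C^2,
$$
which gives (a).

For $\Theta\geq 0$ we have $\mathbb M_{Qm}(\Theta)\leq m\,\mathbb M_Q(\Theta)$.
Take $\Theta=\|f(b+Qmqh)-f(b)\|^2$. By \eqref{spec},
$$
\int|1-e(hq\theta)|^2\,d\sigma_{Qm}(\theta)
\leq m\int|1-e(hmq\theta)|^2\,d\sigma_Q(\theta).
$$
Averaging over $1\leq h\leq N$ and letting $N\to\infty$ gives (b).

Finally, take $c_j=1$ and $w_j=jv$ for $1\leq j\leq q$ in \eqref{spec}. The
vector on the left is a sum of $q$ elements of $A$, and (c) follows.
\end{proof}

\end{document}
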